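\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\oU}{U}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ol}{\overline}
\newcommand{\cf}{\textit{cf.\ }}

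\begin{document}

\title{Weil representations and sharp character bounds\\ for finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every irreducible character $\chi$ of a finite general linear, unitary, symplectic or special orthogonal group of degree $N$ satisfies
$|\chi(g)|\leq \chi(1)^{1-(1-o(1))\supp(g)/N}$.
The estimate is uniform over all finite fields, including those of characteristic two, and Weil representations attain the exponent.
As an application, we show that products of conjugacy classes become equidistributed at a sharp threshold, namely when the sum of the supports passes $N$.
In particular, every random walk generated by a non-central class of support $o(N)$ has a cutoff.
\end{abstract}

\section{Introduction}
The Weil representation of the finite unitary group $\oU_N(\bF_q)$ has the character $(-1)^N(-q)^{\dim\Ker(g-1)}$ (\cf \cite{Ger77}).
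Imai and Tsushima \cite{IT18} realize it in the \'etale cohomology of an affine hypersurface, and obtain from it a Howe correspondence for $(\Sp_{2n},\mathrm{O}_2^-)$ in any characteristic.
One of the main uses of Weil representations and dual pairs over finite fields is to estimate character values of classical groups when the rank is large and $q$ is arbitrary (\cf \cite{Tie10}, \cite{GH17}, \cite{GLT20}).
By the above formula, the value of a Weil character at $g$ can be as large as the $(M/N)$-th power of its degree, where $M$ is the dimension of the largest eigenspace of $g$.

In this paper, we show that this is asymptotically the worst case among all irreducible characters.
Let $G$ be one of
\[
 \GL_N(\bF_q),\quad \oU_N(\bF_q),\quad \Sp_N(\bF_q),\quad \SO_N^{\pm}(\bF_q).
\]
Here $\SO$ is the identity component of the orthogonal group, and we take $N$ even in this case if $q$ is even.
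For $g\in G$, let $M(g)$ be the largest dimension of an eigenspace of $g$ over $\ol{\bF}_q$.
The support of $g$ is $\supp(g)=N-M(g)$.

\begin{thmA}
There is an absolute constant $c$ such that
\[
 \frac{|\chi(g)|}{\chi(1)}\leq \chi(1)^{-(1-cN^{-1/6})\supp(g)/N}
\]
for every $G$ as above, every irreducible complex character $\chi$ of $G$ and every $g\in G$.
\end{thmA}

The exponent is asymptotically attained, for every $q$ and every value of the support, by a constituent of the Weil representation of $\oU_N(\bF_q)$ (Remark \ref{rem:sharp}).

The closest earlier result known to us is the theorem of Larsen and Tiep \cite{LT24a}, which gives such an inequality with a small positive constant in place of $1-cN^{-1/6}$.
It determines mixing times up to a constant factor.
The bounds in \cite{BLST18} and \cite{TT20} have precise exponents, but they assume good characteristic and that the centralizer of $g$ lies in a proper Levi subgroup, and they contain a factor growing rapidly with the rank.
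Precise estimates are also known for transvections in $\GL_N$ (\cite{GH21}), for elements with small centralizer (\cite{GLT20}, \cite{GLT24}), and for characters of small degree at elements of small support (\cite{LT24b}).
For symmetric groups, bounds with the correct exponent are due to Fomin--Lulov \cite{FL95} and Larsen--Shalev \cite{LS08}.
Theorem A is their counterpart for classical groups.

Elements whose supports add up to less than $N$ have a common eigenvector.
The correct exponent shows that this is asymptotically the only obstruction to equidistribution.
Let $G'$ be the commutator subgroup of $G$.

\begin{thmB}
Let $\mathcal{C}_1,\ldots,\mathcal{C}_k$ be conjugacy classes of $G$, and let $\Sigma$ be the sum of their supports.
Let $P$ be the distribution of $x_1\cdots x_k$ for independent uniform $x_i\in\mathcal{C}_i$.
Let $P_0$ be the uniform distribution on the coset of $G'$ containing $\mathcal{C}_1\cdots\mathcal{C}_k$.
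Fix $\varepsilon>0$.
The following hold as $N\to\infty$, uniformly in $q$, $k$ and the classes.
\begin{enumerate}
\item If $\Sigma\geq(1+\varepsilon)N$, the total variation distance between $P$ and $P_0$ tends to $0$.
\item If $\Sigma\leq(1-\varepsilon)N$, this distance tends to $1$.
\item If $\Sigma\geq(2+\varepsilon)N$, we have $P(h)=(1+o(1))P_0(h)$ uniformly in $h\in G$.
\end{enumerate}
\end{thmB}

In particular, the random walk generated by a non-central class of support $\sigma=o(N)$ has a cutoff at time $N/\sigma$.
For transvections in $\mathrm{SL}_N(\bF_q)$, this is due to Hildebrand \cite{Hil92}.
For symmetric groups, the analogous result is \cite{BS19}.
Theorem B applies equally to two classes whose supports add up to at least $(1+\varepsilon)N$.

The proof separates characters by their degrees.
For a small degree, we expand a projector in a Weil representation into Gaussian operators.
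These operators come from Howe's description of the commutant of a dual pair (\cf \cite{GH17}, \cite{Kri24}), and the near-orthogonality of similar operators is used in \cite{GNW21}.
The notion of level is taken from \cite{GLT20}.
We do not need the explicit Howe correspondence of \cite{Pan19} and \cite{MQZ22}.
For a large degree, we expand the character into generalized Green functions.
Their orthogonality relations turn the estimate into a question on the lowest degree of a polynomial with prescribed symmetry.
The use of wave front sets for character bounds comes from \cite{BLST18}.
Finally, we reach elements of small support by multiplying random conjugates, which is an idea of \cite{LT24a}.

We do not claim that the rate $N^{-1/6}$ is optimal.
For $G'$ we obtain Theorem A only when $\supp(g)\leq N/2-1$ (Remark \ref{rem:der}), and we do not treat spin groups.

Section \ref{sec:W} deals with characters of small degree.
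In Section \ref{sec:Green}, we bound a combination of generalized Green functions at a given element.
In Section \ref{sec:deg}, we relate the functions occurring in a character to its degree.
Theorem A is proved in Section \ref{sec:proof}, and Theorem B in Section \ref{sec:mix}.

\subsection*{Notation}
All implied constants are absolute.
Theorem A is trivial for bounded $N$, so we assume that $N$ is larger than a suitable absolute constant.

Let $V$ be the natural module of $G$.
It is a vector space over $\bF$, where $\bF=\bF_{q^2}$ in the unitary case and $\bF=\bF_q$ otherwise.
We put $Q=|\bF|$.
If $G\neq\GL_N(\bF_q)$, let $B$ be the invariant hermitian or bilinear form on $V$, which is nondegenerate.
We write $G=\bfG^F$, where $\bfG$ is $\GL_N$, $\Sp_N$ or $\SO_N$ over $\ol{\bF}_q$.
We put $\kappa=1$ if $\bfG=\GL_N$, and $\kappa=1/2$ otherwise.
We fix a non-trivial additive character $\psi$ of $\bF_q$.
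The Euclidean norm of a partition, a vector or a matrix is denoted by $\|\cdot\|$.

\section{Weil representation}\label{sec:W}
Let $\omega_j$ be the space of complex functions on $V^j=\bF^j\otimes V$.
This is the Schr\"odinger model of the Weil representation for the dual pair formed by $G$ and a classical group of split rank $j$.
Its character is $\tau^j$, where $\tau(g)=Q^{\dim\Ker(g-1)}$.
We equip $\End(\omega_j)$ with the inner product $\langle X,Y\rangle=\Tr(XY^*)$.

\subsection{Gaussian operator}
By the Gram data of $(x_i)\in V^d$, we mean the values $B(x_i,x_l)$, together with the values of the quadratic form at the $x_i$ in the orthogonal case.
The Gram data are empty for $\GL_N(\bF_q)$.

Let $S\subset\bF^k$ be a subspace of dimension $d$.
We identify $S\otimes V$ with $V^d$ by a basis of $S$.
Let $\beta\colon S\otimes V\to\bF_q$ be an $\bF_q$-linear function of the Gram data.
Its polar form is
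\[
 \beta(x+y)-\beta(x)-\beta(y)=\Tr_{\bF/\bF_q}\sum_{i,l}b_{il}B(x_i,y_l),
\]
where the matrix $b$ is hermitian, alternating or symmetric in the unitary, symplectic or orthogonal case respectively.
The matrix $b$ determines $\beta$, also in characteristic two.
Let $\gamma_{S,\beta}$ be the function on $V^k$ which is $\psi\circ\beta$ on $S\otimes V$ and zero elsewhere.

\begin{lem}\label{lem:span}
The number of pairs $(S,\beta)$ and the number of $G$-orbits in $V^k$ are at most $Q^{O(k^2)}$.
If $k<N/2$, the functions $\gamma_{S,\beta}$ span the $G$-invariant functions on $V^k$.
\end{lem}
\begin{proof}
By Witt's theorem, the orbit of $x\in V^k$ under the full isometry group is determined by its Gram data and the smallest $S$ with $x\in S\otimes V$.
The group $G$ has index at most two in the full isometry group.
This gives the first claim.
If $k<N/2$, the two groups have the same orbits, since in the orthogonal case $x$ is fixed by a reflection.
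The second claim follows by Fourier inversion in the Gram data and M\"obius inversion in $S$.
\end{proof}

We assume $1\leq j\leq N/28$ until the end of \S\ref{ssec:proj}.
For $k=2j$, we regard $\gamma_{S,\beta}$ as the kernel of an operator on $\omega_j$, which we call a Gaussian operator.
These operators span $\End_G(\omega_j)$.

\begin{lem}\label{lem:Gauss}
A Gaussian operator is a positive multiple of a partial isometry $T$.
Let $R_T$ be its rank.
\begin{enumerate}
\item We have $|\Tr(gT)|\leq R_T^{M(g)/N}$ for $g\in G$.
\item If $T$ is not invertible, its image embeds into $\omega_{j-1}$ as a representation of $G$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $T$ be the operator with kernel $\gamma=\gamma_{S,\beta}$.
We put $A=V^j$ and $D=|A|$, and write $\widehat{A}$ for the character group of $A$.
For $w=(a,\xi)\in A\times\widehat{A}$, we have the Heisenberg operator $(H_wf)(x)=\xi(x)f(x+a)$.
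It satisfies $gH_wg^{-1}=H_{gw}$, and $\Tr H_w=0$ for $w\neq0$.

Let $\Lambda$ be the group of pairs $(w,w')$ such that $H_wTH_{w'}^{-1}$ is a multiple of $T$.
For $w=(a,\xi)$ and $w'=(a',\xi')$, this operator has the kernel $\xi(x)\gamma(x+a,y+a')\xi'(y)^{-1}$.
Hence $(w,w')\in\Lambda$ if and only if $z=(a,a')$ lies in $S\otimes V$ and the restriction of $(\xi,\xi'^{-1})$ to $S\otimes V$ is inverse to the character given by the polar form of $\beta$ at $z$.
In particular, $|\Lambda|=D^2$.
If $G\neq\GL_N(\bF_q)$, we identify $\widehat{A}$ with $V^j$ by $B$.
Then $\Lambda=\Lambda_0\otimes V$ for a subspace $\Lambda_0\subset\bF^{2j}\times\bF^{2j}$.
For $\GL_N(\bF_q)$, we have $\Lambda=(\Lambda_0\otimes V)\oplus(\Lambda_1\otimes V^*)$ for subspaces $\Lambda_0,\Lambda_1\subset\bF^j\times\bF^j$.

For $(w,w')\in\Lambda$, we take the scalar $c_{w,w'}$ such that $Y\mapsto c_{w,w'}H_wYH_{w'}^{-1}$ fixes $T$.
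These maps form a group of unitary operators on $\End(\omega_j)$, and their average has trace one.
Therefore
\begin{equation}\label{eq:av}
 \frac{\langle Y,T\rangle}{\|T\|^2}T=\frac{1}{D^2}\sum_{(w,w')\in\Lambda}c_{w,w'}H_wYH_{w'}^{-1}.
\end{equation}
We multiply this by $Y^*$ on the right and sum over an orthonormal basis of $\End(\omega_j)$.
Since $\sum_YYZY^*=\Tr Z$, we obtain
\[
 \frac{TT^*}{\|T\|^2}=\frac{1}{D}\sum_{w\in K}c_{w,0}H_w,\qquad K=\{w\mid(w,0)\in\Lambda\}.
\]
This is a multiple of the projector onto the vectors fixed by all $c_{w,0}H_w$, whose rank is $D/|K|$.
Hence we can rescale $T$ to a partial isometry, and $\|T\|^2=R_T=D/|K|$.
By symmetry, the kernels of both projections of $\Lambda$ have order $|K|$.

We show the first claim.
Taking $Y=g^{-1}$ in \eqref{eq:av} and pairing with $Y$, we have
\begin{equation}\label{eq:tr}
 |\Tr(gT)|^2\leq|K|^{-1}\,\bigl|\{w\mid(w,gw)\in\Lambda\}\bigr|.
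\end{equation}
Let $k_1,k_2$ be the dimensions of the kernels of the two projections of $\Lambda_0$.
We claim that
\begin{equation}\label{eq:pencil}
 \dim\{w\mid(w,gw)\in\Lambda_0\otimes V\}\leq Nk_1+M(g)(\dim\Lambda_0-k_1-k_2).
\end{equation}
We decompose the pair of projections into Kronecker blocks over $\ol{\bF}_q$, and check this for each block.
The two kernels meet trivially, so the right hand side is non-negative.
A block of size $e$ with both maps invertible contributes at most $eM(g)$ to the left hand side, as we see by triangularization.
A block whose source has dimension one more than its target contributes $N$, and has $k_1=k_2=1$.
The other blocks contribute zero because $g$ is invertible.
This proves \eqref{eq:pencil}.
The same inequality holds for $\Lambda_1\otimes V^*$.
Hence the set in \eqref{eq:tr} has at most $|K|(D^2/|K|^2)^{M(g)/N}$ elements, which gives the first claim.

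We show the second claim.
We have $K\neq0$.
If some element of $K$ has a non-zero component in $A$, the projection of $K$ to $A$ contains $l\otimes V$ for a line $l\subset\bF^j$.
A function in the image of $T$ is then determined by its restriction to $l'\otimes V$, where $l'$ is a complement of $l$.
Otherwise, $K$ consists of characters which are trivial on the first projection of $S\otimes V$.
Then every function in the image is supported on $l'\otimes V$ for a fixed hyperplane $l'$.
In both cases, the restriction to $l'\otimes V$ is the required embedding.
\end{proof}

In the sequel, Gaussian operators are normalized to be partial isometries.

\subsection{Expansion of a projector}\label{ssec:proj}
\begin{lem}\label{lem:exp}
Let $\Pi$ be the orthogonal projector onto a subrepresentation $\rho$ of $\omega_j$, and write $\Pi=\sum_Ta_TT$ with Gaussian operators $T$.
If $14j/N\leq\theta\leq1-14j/N$, we have $|a_T|\leq2(\rho(1)/R_T)^{\theta}$ for all $T$.
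\end{lem}
\begin{proof}
Let $T$ and $T'$ correspond to $(S,\beta)$ and $(S',\beta')$.
We put $S''=S\cap S'$ and
\[
 d(T,T')=\dim S/S''+\dim S'/S''+\rk\bigl((b-b')|_{S''}\bigr).
\]
This is zero only if $(S,\beta)=(S',\beta')$.
The square of the absolute value of a quadratic Gauss sum is at most the order of the group times the order of the radical.
Applying this to $\beta-\beta'$ on $S''\otimes V$, we have
\[
 |\langle T',T\rangle|\leq Q^{-Nd(T,T')/2}(R_TR_{T'})^{1/2}.
\]
We also have $|\langle T',T\rangle|\leq\min(R_T,R_{T'})$, since the operators are partial isometries.
We put $\eta=\min(\theta,1-\theta)$.
The geometric mean of these two inequalities with weights $2\eta$ and $1-2\eta$ gives
\begin{equation}\label{eq:gram}
 |\langle T',T\rangle|\leq Q^{-\eta Nd(T,T')}R_T^{1-\theta}R_{T'}^{\theta}.
\end{equation}

For given $T$ and $d$, there are at most $Q^{12jd}$ operators $T'$ with $d(T,T')=d$.
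Indeed, there are at most $Q^{2jd}$ choices for each of $S''$ and $S'$.
There are at most $Q^{4jd}$ choices for each of $(b-b')|_{S''}$ and the extension of $b'$ from $S''$ to $S'$.
Since $\eta N\geq14j$, we obtain $\sum_{T'\neq T}Q^{-\eta Nd(T,T')}\leq1/3$.

We take $T$ for which $x=|a_T|R_T^{\theta}$ is largest.
We have
\[
 a_TR_T=\langle\Pi,T\rangle-\sum_{T'\neq T}a_{T'}\langle T',T\rangle,\qquad
 |\langle\Pi,T\rangle|\leq\min(\rho(1),R_T)\leq\rho(1)^{\theta}R_T^{1-\theta}.
\]
Dividing by $R_T^{1-\theta}$ and using \eqref{eq:gram}, we obtain $x\leq\rho(1)^{\theta}+x/3$.
\end{proof}

\begin{prop}\label{prop:level}
Let $\rho$ be an irreducible constituent of $\omega_j$.
\begin{enumerate}
\item We have $|\rho(g)|\leq Q^{O(j^2)}\rho(1)^{(M(g)+14j)/N}$ for $g\in G$.
\item If $\rho$ does not occur in $\omega_{j-1}$, we have $\rho(1)\geq Q^{Nj-O(j^2)}$.
\end{enumerate}
\end{prop}
\begin{proof}
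The first claim is trivial if $M(g)+14j\geq N$.
Otherwise, we apply Lemma \ref{lem:exp} with $\theta=\max(M(g),14j)/N$.
By Lemma \ref{lem:Gauss}, each of the $Q^{O(j^2)}$ terms of $\rho(g)=\sum_Ta_T\Tr(gT)$ has absolute value at most $2\rho(1)^{\theta}$.

Under the assumption of the second claim, we have $T\Pi=0$ for every non-invertible $T$ by Lemma \ref{lem:Gauss}.
We take operator norms in $\Pi=\sum_Ta_TT\Pi$, and use Lemma \ref{lem:exp} with $\theta=1/2$.
This gives $1\leq Q^{O(j^2)}(\rho(1)/Q^{Nj})^{1/2}$.
\end{proof}

\subsection{Character of small degree}
\begin{prop}\label{prop:small}
Let $\chi$ be a non-linear irreducible character of $G$, and write $\chi(1)=Q^{tN}$.
Then $t\geq1/4$.
If $t\leq N^{2/3}$, we have
\[
 |\chi(g)|\leq\chi(1)^{M(g)/N+O(N^{-1/6})}\qquad\textrm{for $g\in G$.}
\]
\end{prop}
\begin{proof}
We may assume $t\leq N^{2/3}$.
Let $\mathcal{A}$ be the algebra of linear endomorphisms of a representation affording $\chi$.
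It affords $|\chi|^2$ under conjugation.
Let $\mathcal{A}_i$ be the sum of its irreducible subrepresentations which occur in $\omega_i$.
We have $\mathcal{A}_0=\bC$, $\mathcal{A}_i\subset\mathcal{A}_{i+1}$ and $\mathcal{A}_i\mathcal{A}_l\subset\mathcal{A}_{i+l}$.

The group $G$ is generated by the elements $g$ with $\rk(g-1)\leq2$.
The set of these elements is an equivariant image of a $G$-stable subset of $V^2\times(V^*)^2$, and $\bC[V^*]\simeq\bC[V]$.
Hence their images lie in $\mathcal{A}_4$, and $\mathcal{A}_4$ generates the algebra $\mathcal{A}$.

We put $j=\lceil4t\rceil$.
If $1\leq i\leq j+4$ and $\mathcal{A}_i\neq\mathcal{A}_{i-1}$, Proposition \ref{prop:level} gives $Q^{2tN}=\dim\mathcal{A}\geq Q^{Ni/2}$, that is, $i\leq4t$.
Hence $\mathcal{A}_j\mathcal{A}_4\subset\mathcal{A}_{j+4}=\mathcal{A}_j$, and so $\mathcal{A}=\mathcal{A}_j$.
Since $\mathcal{A}\neq\mathcal{A}_0$, we also obtain $4t\geq1$.
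In particular, $j\leq8t$.

Let $\nu$ be the length of the representation $\mathcal{A}$.
We put $e=\lceil N^{1/6}\rceil$.
By H\"older's inequality for the probability measure $|\chi|^2/|G|$ and Lemma \ref{lem:span}, we have
\[
 \nu\leq\langle|\chi|^2,\tau^j\rangle_G\leq\langle|\chi|^2,\tau^{je}\rangle_G^{1/e}
 \leq\chi(1)^{2/e}Q^{O(j^2e)}\leq\chi(1)^{O(N^{-1/6})}.
\]
Proposition \ref{prop:level} gives $|\chi(g)|^2\leq\nu Q^{O(j^2)}\chi(1)^{2(M(g)+14j)/N}$, which implies the claim.
\end{proof}

\section{Generalized Green function}\label{sec:Green}
\subsection{Weyl group}
For partitions $\lambda$ and $\mu$, we write $\lambda'$ for the conjugate, $\lambda+\mu$ for the entrywise sum, $\lambda\cup\mu$ for the union of the parts, and $\lambda\trianglelefteq\mu$ for the dominance order.
If $\lambda\trianglelefteq\mu$, then $\lambda$ is the image of $\mu$ under a doubly stochastic matrix, and so $\|\lambda\|\leq\|\mu\|$.
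We label the irreducible representations of $\fS_k$ so that $(k)$ is trivial.
By the Littlewood--Richardson rule, $\Ind(\mu\boxtimes\nu)$ contains $\mu+\nu$, and each of its constituents $\lambda$ satisfies
\begin{equation}\label{eq:LR}
 \mu\cup\nu\trianglelefteq\lambda\trianglelefteq\mu+\nu.
\end{equation}

Let $B_k\supset D_k$ be the classical Weyl groups acting on $\bC^k$.
The irreducible representations of $B_k$ are labelled by bipartitions $(\alpha,\beta)$.
The restriction of $(\alpha,\beta)$ to $\fS_k$ is $\Ind(\alpha\boxtimes\beta)$.
Induction from $B_a\times B_b$ to $B_{a+b}$ follows the Littlewood--Richardson rule in each component.
To an irreducible representation of $D_k$, we attach a bipartition whose restriction contains it, which is unique up to order.

For an irreducible representation $E$ of $W\in\{\fS_k,B_k,D_k\}$, we put $r(E)=\lambda$ if $E$ is labelled by $\lambda$, and $r(E)=\alpha\cup\beta$ if it is labelled by $(\alpha,\beta)$.
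We put $r^*(E)=r(E\otimes\sgn)$, which is $\lambda'$ or $(\alpha+\beta)'$.
Let $\kappa_W=1$ if $W=\fS_k$, and $\kappa_W=1/2$ otherwise.

\begin{lem}\label{lem:mindeg}
Let $E$ and $E'$ be irreducible, and assume $\Hom_W(E',E\otimes\Sym^d\bC^k)\neq0$.
Then there is a matrix $z$ of non-negative integers with row sums $r^*(E')$ and column sums $r(E)$ such that $d\geq(\|z\|^2-k)/(2\kappa_W)$.
\end{lem}
\begin{proof}
Let $W=\fS_k$.
Then $E$ is contained in the representation induced from the trivial character of the Young subgroup of type $r(E)$.
Similarly, $E'$ is contained in the one induced from the sign character of the Young subgroup of type $r^*(E')$.
By the Mackey formula, there is a matrix $z$ with the required sums such that $\Sym^d\bC^k$ contains the sign character of $\prod\fS_{z_{il}}$.
Such a polynomial is divisible by a product of Vandermonde determinants.
Hence $d\geq\sum z_{il}(z_{il}-1)/2$.

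Let $W=B_k$.
We use products of hyperoctahedral groups of types $r(E)$ and $r^*(E')$, with linear characters which restrict to the trivial and the sign character on the symmetric groups.
In the same way, we find a non-zero polynomial of degree $d$ transforming by a linear character of $\prod B_{z_{il}}$ which is the sign character on $\prod\fS_{z_{il}}$.
It is divisible by $x^2-y^2$ for any two variables $x,y$ in the same block.
Hence $d\geq\sum z_{il}(z_{il}-1)$.
The case $W=D_k$ follows by inducing $E$ and $E'$ to $B_k$.
\end{proof}

\subsection{Generalized Springer correspondence}\label{ssec:Spr}
Let $s\in G$ be semisimple, and let $C$ be its connected centralizer in $\bfG$.
Over $\ol{\bF}_q$, we have $C=\prod_aC_a$, where $C_a$ is $\GL_{n_a}$, $\Sp_{n_a}$ or $\SO_{n_a}$.
We put $\kappa_a=1$ for a general linear factor.
We put $\kappa_a=1/2$ for the other factors, which belong to the eigenvalues $\pm1$ in the symplectic and orthogonal cases.
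Then $\sum_a\kappa_an_a=\kappa N$.

For a unipotent $u\in C$, let $m_a(u)$ be the conjugate of the Jordan type of its component in $C_a$.
We use the same notation for the class of $u$.
For $u\in C^F$, we have
\begin{equation}\label{eq:cent}
 \log_q|Z_{C^F}(u)|=\dim Z_C(u)+O(N)=\sum_a\kappa_a\|m_a(u)\|^2+O(N)
\end{equation}
(\cf \cite[\S13.1]{Car85} and \cite{Hes79}).

We recall some facts which hold for every $q$.
Let $\iota=(\cO_\iota,\mathcal{E}_\iota)$ be a pair of a unipotent class of $C$ and an irreducible equivariant local system on it.
By \cite{Lus84}, it determines a Levi subgroup $L_0$ with a cuspidal pair, which we call the block of $\iota$, and an irreducible representation $E_\iota$ of $W=N_C(L_0)/L_0$.
This gives a bijection between the pairs in a block and the irreducible representations of $W$.
We write $W=\prod_aW_a$ and $E_\iota=\boxtimes_aE_{\iota,a}$.
We have the following description (\cf \cite{Lus84}, \cite{LuSp85}).
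\begin{itemize}
\item For a general linear factor, $W_a=\fS_{n_a}$, and $E_{\iota,a}$ is labelled by the Jordan type.
We put $m_a^0=0$ in this case.
\item For another factor, the component of $L_0$ is $\GL_1^{k}\times C_a^0$, where $C_a^0$ is of the same type as $C_a$, and $W_a$ is $B_k$ or $D_k$.
The cuspidal class of $C_a^0$ has Jordan blocks of distinct sizes.
Let $m_a^0$ be the conjugate of its Jordan type.
All entries of $m_a^0$ are $O(N^{1/2})$.
\end{itemize}
The group $W$ acts on $\mathfrak{z}=X_*(Z(L_0)^\circ)\otimes\bC$ as the sum of the standard representations $\bC^k$ of its factors.

For an $F$-stable pair $\iota$, let $X_\iota$ be the characteristic function of its intersection cohomology complex.
It is a class function on $C^F$ supported on unipotent elements.
With the usual normalization, we have the following (\cf \cite[\S24]{Lus86} and \cite{DLM03} for (G1) and (G2), and \cite[Theorem 8.3]{Lus84} for (G3)).
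\begin{itemize}
\item[(G1)] For a closed $F$-stable union $\mathcal{Y}$ of unipotent classes, the $X_\iota$ with $\cO_\iota\subset\mathcal{Y}$ form a basis of the class functions supported on $\mathcal{Y}^F$.
\item[(G2)] Functions in different blocks are orthogonal.
In one block, we have
\[
 \langle X_\iota,X_{\iota'}\rangle_{C^F}=\frac{1}{|W|}\sum_{w\in W}
 \frac{\Tr(w\phi,\widetilde{E}_\iota)\,\ol{\Tr(w\phi,\widetilde{E}_{\iota'})}}{\det(q-w\phi\mid\mathfrak{z})},
\]
where $\phi$ is the automorphism of finite order of $\mathfrak{z}$ induced by $F$, and $\widetilde{E}_\iota$ is an extension of $E_\iota$ to $W\rtimes\langle\phi\rangle$.
\item[(G3)] Let $\iota'$ be a pair for a Levi subgroup of $C$ containing $L_0$, with the same cuspidal pair as $\iota$.
If $E_{\iota'}$ occurs in the restriction of $E_\iota$, we have $\cO_{\iota'}\subset\ol{\cO}_\iota$.
\end{itemize}

\begin{lem}\label{lem:Jordan}
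We have $m_a(\cO_\iota)\trianglelefteq\kappa_a^{-1}r^*(E_{\iota,a})+m_a^0$.
\end{lem}
\begin{proof}
This is an equality for a general linear factor.
Otherwise, let $(\alpha,\beta)$ be the bipartition of $E_{\iota,a}$.
Its restriction to $\fS_k$ contains $\alpha+\beta$, where we choose the appropriate one of the two standard subgroups $\fS_k$ if $W_a=D_k$.
We apply (G3) to the Levi subgroup $\GL_k\times C_a^0$.
Then the closure of the class contains an element whose Jordan type is the union of two copies of $\alpha+\beta$ and the cuspidal Jordan type.
We obtain the claim by passing to conjugate partitions.
\end{proof}

\subsection{Estimate of a value}
For a pair $\iota$, we put
\[
 c(\iota)=\kappa^{-1}\sum_ar(E_{\iota,a}),\qquad
 e(\iota)=\frac{\kappa}{2}\bigl(N^2-\|c(\iota)\|^2\bigr).
\]

\begin{prop}\label{prop:value}
Let $f=\sum_\iota a_\iota X_\iota$ be non-zero with $\langle f,f\rangle_{C^F}\leq2$.
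Let $e$ be the maximum of $e(\iota)$ for $a_\iota\neq0$.
For a unipotent $u\in C^F$, we have
\[
 |f(u)|\leq q^{eM(su)/N+O(N^{3/2})}.
\]
\end{prop}
\begin{proof}
Let $\delta$ be the function which is $|Z_{C^F}(u)|^{1/2}$ on the $C^F$-class of $u$ and zero elsewhere.
It has norm one, and $f(u)=|Z_{C^F}(u)|^{1/2}\langle f,\delta\rangle$.
By (G1), we have $\delta=\sum b_{\iota'}X_{\iota'}$, where each $\cO_{\iota'}$ lies in the closure of the class of $u$.

The determinants in (G2) are positive and at most $(q+1)^N$.
By the orthogonality of characters on the coset $W\phi$, we have $\sum|a_\iota|^2\leq2(q+1)^N$ and $\sum|b_{\iota'}|^2\leq(q+1)^N$.
There are $2^{O(N)}$ pairs.
Hence
\begin{equation}\label{eq:one}
 |f(u)|\leq q^{O(N)}|Z_{C^F}(u)|^{1/2}\,|\langle X_\iota,X_{\iota'}\rangle|
\end{equation}
for some $\iota,\iota'$ with $a_\iota b_{\iota'}\neq0$.
We may assume that they lie in the same block.

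Expanding the reciprocal of the determinant in (G2), we have
\[
 |\langle X_\iota,X_{\iota'}\rangle|\leq\sum_{i\geq0}q^{-i}\dim\Hom_W(E_{\iota'},E_\iota\otimes\Sym^i\mathfrak{z}).
\]
Let $d$ be the first index giving a non-zero term.
We have $d\leq N^2$, because the coinvariant algebra is the regular representation.
The dimension in the $i$-th term is at most $|W|(i+1)^N$.
Hence the sum is at most $q^{-d+O(N\log N)}$.
We put $m_a=m_a(u)$ and $M=M(su)$.
By \eqref{eq:cent} and \eqref{eq:one}, it suffices to show
\begin{equation}\label{eq:goal}
 \frac12\sum_a\kappa_a\|m_a\|^2-d\leq\frac{M}{N}e(\iota)+O(N^{3/2}).
\end{equation}

We apply Lemma \ref{lem:mindeg} to each factor.
In the resulting matrix, we add the $i$-th entry of $\kappa_am_a^0$ to the $i$-th row, using a new column for each $i$.
In total, this increases the squared norms by $O(N^{3/2})$.
Since $m_a\trianglelefteq m_a(\cO_{\iota'})$, the new row sums dominate $\kappa_am_a$ by Lemma \ref{lem:Jordan}.
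Left multiplication by a doubly stochastic matrix preserves the column sums and does not increase the norm.
Hence we obtain non-negative real matrices $z^a$ with row sums $\kappa_am_a$, whose column sums are entrywise at least $r(E_{\iota,a})$, such that
\[
 d\geq\sum_a\frac{\|z^a\|^2}{2\kappa_a}-O(N^{3/2}).
\]

We write the $i$-th non-zero row of $z^a$ as $\kappa_am_{a,i}y_{a,i}$ with a probability vector $y_{a,i}$.
We have $m_{a,i}\leq M$ and $\sum_{a,i}\kappa_am_{a,i}=\kappa N$.
The function $1-\|y\|^2$ is non-negative and concave on probability vectors.
Therefore the left hand side of \eqref{eq:goal} is, up to $O(N^{3/2})$, at most
\begin{align*}
 \frac12\sum_{a,i}\kappa_am_{a,i}^2\bigl(1-\|y_{a,i}\|^2\bigr)
 &\leq\frac{M}{2}\sum_{a,i}\kappa_am_{a,i}\bigl(1-\|y_{a,i}\|^2\bigr)\\
 &\leq\frac{M\kappa N}{2}\Bigl(1-\frac{\|c(\iota)\|^2}{N^2}\Bigr)=\frac{M}{N}e(\iota).\qedhere
\end{align*}
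\end{proof}

\section{Relation with degree}\label{sec:deg}
Let $\chi$ be an irreducible character of $G$.
By Lusztig's classification, $\chi(1)$ is the value at $q$ of its degree polynomial.
This is $n_\chi^{-1}$ times a monic divisor of the order polynomial of $G$, where $n_\chi\leq2^{O(N)}$ (\cf \cite{GM20}).
Let $A_\chi$ be the degree of this polynomial.
The order polynomial has $O(N\log N)$ cyclotomic factors, and a cyclotomic polynomial of degree $d$ has value at least $q^d/4$ at $q$.
Hence we have
\begin{equation}\label{eq:A}
 \log_q\chi(1)\geq A_\chi-O(N\log N).
\end{equation}

Let $s$ and $C$ be as in \S\ref{ssec:Spr}.
Let $\chi_s$ be the function $u\mapsto\chi(su)$ on the unipotent elements of $C^F$, extended by zero.
The rest of this section is devoted to the following statement.

\begin{prop}\label{prop:deg}
If $X_\iota$ has a non-zero coefficient in $\chi_s$, we have $e(\iota)\leq A_\chi+O(N^{3/2})$.
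\end{prop}

\subsection{Good characteristic}
We assume that $\bfG=\GL_N$ or that $q$ is odd.
Let $H$ be $\bfG$ or $C$.
We recall the generalized Gelfand--Graev character $\Gamma_v^H$ of a unipotent element $v\in H^F$.
Let $\xi$ be the corresponding $F$-fixed nilpotent element.
We take an $F$-stable Dynkin grading in which $\xi$ has weight $-2$.
Let $U_H$ be the group of rational points of the unipotent subgroup of $H$ with weights at least $2$.
Then $\varphi(x)=\psi(\Tr(\xi(x-1)))$ is a linear character of $U_H$, and $\Ind_{U_H}^{H^F}\varphi$ is a positive multiple of $\Gamma_v^H$.

Let $\widehat{\iota}$ be the pair in the block of $\iota$ with $E_{\widehat{\iota}}=E_\iota\otimes\sgn$.
We use two results of Lusztig \cite[Theorem 7.3 and Theorem 11.2]{Lus92}, which hold under our assumption by Taylor \cite{Tay16}.
\begin{itemize}
\item[(W1)] The function $v\mapsto\langle X_\iota,\Gamma_v^C\rangle$ is supported on $\ol{\cO}_{\widehat{\iota}}$.
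For a fixed class $\cO$, these functions for the pairs with $\cO_{\widehat{\iota}}=\cO$ are linearly independent on $\cO^F$.
\item[(W2)] If $\langle\chi,\Gamma_v^{\bfG}\rangle\neq0$, the class of $v$ in $\bfG$ has dimension at most $2A_\chi$, which is the dimension of the wave front set of $\chi$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:deg} in good characteristic]
We consider the classes $\cO_{\widehat{\iota'}}$ such that $X_{\iota'}$ occurs in $\chi_s$.
Among them, we take a maximal one whose closure contains $\cO_{\widehat{\iota}}$.
By (W1), it contains an element $v$ with $\langle\chi_s,\Gamma_v^C\rangle\neq0$.

The Dynkin grading is determined by Jordan blocks, so a grading for $\xi$ in $C$ is also one in $\bfG$.
The element $s$ normalizes the $p$-group $U=U_{\bfG}$ and fixes $\varphi$, and its centralizer in $U$ is $U_C$.
By the Jordan decomposition and the Schur--Zassenhaus theorem, the map
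\[
 U\times U_C\to sU;\quad(x,y)\mapsto xsyx^{-1}
\]
is surjective with fibers of order $|U_C|$.
Hence
\[
 \frac{1}{|U|}\sum_{x\in U}\chi(sx)\ol{\varphi(x)}=\frac{1}{|U_C|}\sum_{y\in U_C}\chi(sy)\ol{\varphi(y)}\neq0.
\]
The left hand side is the trace of $s$ on the $\varphi$-isotypic part of $\chi|_U$.
Therefore $\langle\chi,\Gamma_v^{\bfG}\rangle\neq0$.
By (W2), the $\bfG$-class containing $\cO_{\widehat{\iota}}$ has dimension at most $2A_\chi$.

The conjugate of the Jordan type of this class in $\bfG$ is $m=\sum_a(\kappa_a/\kappa)m_a(\cO_{\widehat{\iota}})$.
By Lemma \ref{lem:Jordan}, we have $m\trianglelefteq c(\iota)+\sum_am_a^0$.
Hence $\|m\|^2\leq\|c(\iota)\|^2+O(N^{3/2})$.
The dimension of the class is $\kappa(N^2-\|m\|^2)+O(N)$, which is at least $2e(\iota)-O(N^{3/2})$.
\end{proof}

\subsection{Characteristic two}
We assume that $q$ is even and that $\bfG$ is $\Sp_N$ or $\SO_N$.
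The centralizers of semisimple elements in $\bfG$ and in its dual group are Levi subgroups.
Hence we have
\begin{equation}\label{eq:Jdec}
 \chi=\pm R_L^{\bfG}(\theta\chi_L),\qquad A_\chi=\tfrac12(\dim\bfG-\dim L)+A_{\chi_L}
\end{equation}
for an $F$-stable Levi subgroup $L$, a linear character $\theta$ of $L^F$ of odd order and a unipotent character $\chi_L$ of $L^F$ (\cf \cite{DM20}).
Here $R_L^{\bfG}$ is the Lusztig induction, and we write ${}^*\!R_L^{\bfG}$ for its adjoint.
Over $\ol{\bF}_q$, we have $L=\prod_b\GL_{k_b}\times\bfG_1$ with $\bfG_1$ of the same type as $\bfG$.
The character $\chi_L$ is labelled by partitions $\lambda^b$ and the symbol of a unipotent character $\chi_1$ of $\bfG_1^F$.

Recall that a symbol consists of two rows of distinct non-negative integers.
Its bipartition is obtained by subtracting $0,1,2,\ldots$ from each row written in increasing order.
All Levi subgroups of $\bfG$ have connected center, and their cuspidal unipotent character sheaves are supported on unipotent elements modulo the center.
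The identification of almost characters with characteristic functions of character sheaves (\cite{Sho95}, \cf \cite{Sho09}) and its compatibility with the Lusztig induction (\cite{Asa84}, \cite{Lus90}, \cite{Sho96}) give the following for every even $q$.
\begin{itemize}
\item[(E1)] The restriction of $\chi_L$ to unipotent elements is a linear combination of functions $X_{\iota_0}$ on $L^F$ such that $E_{\iota_0}$ is labelled by the $\lambda^b$ and by the bipartition of a symbol having the same entries as the symbol of $\chi_1$.
\item[(E2)] Let $L_1\subset L_2$ be $F$-stable Levi subgroups of $\bfG$.
If $X_{\iota_2}$ occurs in $R_{L_1}^{L_2}X_{\iota_1}$, or $X_{\iota_1}$ occurs in ${}^*\!R_{L_1}^{L_2}X_{\iota_2}$, then $\iota_1$ and $\iota_2$ have the same cuspidal pair and $E_{\iota_1}$ occurs in the restriction of $E_{\iota_2}$.
\end{itemize}

\begin{lem}\label{lem:symbol}
Let $n$ be the rank of $\bfG_1$.
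If $(\alpha,\beta)$ is the bipartition of a symbol $Z$ having the same entries as the symbol of $\chi_1$, we have
$A_{\chi_1}\geq n^2-\|\alpha\|^2-\|\beta\|^2-O(n^{3/2})$.
\end{lem}
\begin{proof}
Let $z_1,\ldots,z_e$ be the entries of $Z$.
By the degree formula in \cite[\S13.8]{Car85}, we have $A_{\chi_1}=n^2+\Phi(Z)+O(n)$, where
\[
 \Phi(Z)=\sum_{i<l}\max(z_i,z_l)-\sum_iz_i(z_i+1)-\sum_{1\leq i\leq e/2}\binom{e-2i}{2}.
\]
The function $\Phi$ is invariant under the shift of symbols.
Let $d=O(n^{1/2})$ be the difference of the lengths of the rows of $Z$.
Let $Z^0$ be the symbol with rows $0,1,2,\ldots$ of the same lengths.
It is equivalent to a symbol with the single row $0,\ldots,d-1$, so $\Phi(Z^0)=O(d^3)$.

We write $z_i=z_i^0+\lambda_i$, where the $\lambda_i$ are the parts of $\alpha$ and $\beta$.
At least $2z_i^0-d$ entries of $Z^0$ are smaller than $z_i^0$.
Hence
\begin{align*}
 \Phi(Z)-\Phi(Z^0)&\geq\sum_i\lambda_i(2z_i^0-d)-\sum_i(2z_i^0\lambda_i+\lambda_i^2+\lambda_i)\\
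 &\geq-\|\alpha\|^2-\|\beta\|^2-(d+1)n.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:deg} in characteristic two]
We apply the character formula for the Lusztig induction (\cf \cite{DM20}) to \eqref{eq:Jdec}.
After conjugating $(L,\theta,\chi_L)$ in $G$, we may assume that $s\in L$ and that $X_\iota$ occurs in $R_{L_1}^C((\chi_L)_s)$, where $L_1=L\cap C$.
For a unipotent $v\in L_1^F$, we have
\[
 \chi_L(sv)=({}^*\!R_{L_1}^L\chi_L)(sv)=({}^*\!R_{L_1}^L\chi_L)(v).
\]
The first equality holds since $L_1$ is the centralizer of $s$ in $L$.
The second holds since unipotent characters are trivial on the center.
By (E1) and (E2), there is $\iota_0$ as in (E1) such that $E_{\iota_0}$ and $E_\iota$ have a common constituent on the relative Weyl group of $L_1$.
This group is the intersection of the relative Weyl groups of $L$ and $C$, which we regard as subgroups of some $B_k$.
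By the Mackey formula for finite groups, there is an irreducible representation $(\mu,\nu)$ of $B_k$ whose restrictions contain $E_{\iota_0}$ and $E_\iota$ respectively.

Let $(\alpha,\beta)$ be the bipartition in $E_{\iota_0}$.
By \eqref{eq:LR}, there are bipartitions $(\mu^b,\nu^b)$ such that
\[
 \lambda^b\trianglelefteq\mu^b+\nu^b,\qquad\alpha\cup\bigcup_b\mu^b\trianglelefteq\mu,\qquad\beta\cup\bigcup_b\nu^b\trianglelefteq\nu.
\]
Hence we have
\begin{equation}\label{eq:ind}
 \|\mu\cup\nu\|^2\geq\frac12\sum_b\|\lambda^b\|^2+\|\alpha\|^2+\|\beta\|^2.
\end{equation}
Similarly, there are bipartitions $(\mu_a,\nu_a)$ with $\mu\trianglelefteq\sum_a\mu_a$, $\nu\trianglelefteq\sum_a\nu_a$ and $\mu_a\cup\nu_a\trianglelefteq r(E_{\iota,a})$.
Hence we have
\begin{equation}\label{eq:res}
 \mu\cup\nu\trianglelefteq\Bigl(\sum_a\mu_a\Bigr)\cup\Bigl(\sum_a\nu_a\Bigr)\trianglelefteq\sum_a(\mu_a\cup\nu_a)\trianglelefteq\frac12c(\iota).
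\end{equation}
The factor $\GL_{k_b}$ contributes $(k_b^2-\|\lambda^b\|^2)/2$ to $A_{\chi_L}$.
By \eqref{eq:Jdec} and Lemma \ref{lem:symbol}, we have
\[
 A_\chi\geq\frac{N^2}{4}-\frac12\sum_b\|\lambda^b\|^2-\|\alpha\|^2-\|\beta\|^2-O(N^{3/2}).
\]
By \eqref{eq:ind} and \eqref{eq:res}, this is at least $(N^2-\|c(\iota)\|^2)/4-O(N^{3/2})=e(\iota)-O(N^{3/2})$.
\end{proof}

\section{Character bound}\label{sec:proof}
\begin{thm}\label{thm:add}
For every irreducible character $\chi$ of $G$ and $g\in G$, we have
\[
 |\chi(g)|\leq\chi(1)^{M(g)/N+O(N^{-1/6})}.
\]
\end{thm}
\begin{proof}
Let $g=su$ be the Jordan decomposition.
Since $\langle\chi,\chi\rangle_G=1$, we have $\langle\chi_s,\chi_s\rangle_{C^F}\leq[Z_G(s):C^F]\leq2$.
By Proposition \ref{prop:value}, Proposition \ref{prop:deg} and \eqref{eq:A}, we obtain
\[
 |\chi(g)|\leq q^{O(N^{3/2})}\chi(1)^{M(g)/N}.
\]
This proves the claim if $\chi(1)\geq Q^{N^{5/3}}$.
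The remaining non-linear characters are covered by Proposition \ref{prop:small}, and the claim is trivial for linear characters.
\end{proof}

Theorem \ref{thm:add} says nothing when the support is very small.
The next lemma shows that supports are nearly additive under random multiplication.

\begin{lem}\label{lem:prod}
Let $g\in G$ have support $\sigma$ with $1\leq\sigma\leq N/20$.
We put $k=\lfloor N/(10\sigma)\rfloor$.
Let $h$ be the product of $k$ independent uniform conjugates of $g$.
If $1\leq y\leq|G|^{1/(2N)}$, the expectation of $y^{k\sigma-\supp(h)}$ is at most $2$.
\end{lem}
\begin{proof}
Let $a$ be the eigenvalue of $g$ whose eigenspace has dimension $N-\sigma>N/2$.
Then $a\in\bF$, and $a^{-1}g$ preserves the form if there is one.
We write $a^{-1}g-1=\sum_{l=1}^{\sigma}v_l\otimes\varphi_l$ with independent $v_l\in V$ and independent $\varphi_l\in V^*$.
Let $h=\prod_ix_igx_i^{-1}$.
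Let $k\sigma-d_1$ and $k\sigma-d_2$ be the ranks of the families $(x_iv_l)$ and $(x_i\varphi_l)$.
If $G\neq\GL_N(\bF_q)$, their spans correspond under $B$, so that $d_1=d_2$.

Expanding the product, we have $a^{-k}h-1=Y_1Y_2Y_3$.
Here $Y_1$ has the columns $x_iv_l$, $Y_3$ has the rows $x_i\varphi_l$, and $Y_2$ is unitriangular.
Since $k\sigma<N/2$, Sylvester's inequality gives
\[
 \supp(h)=\rk(a^{-k}h-1)\geq k\sigma-d_1-d_2.
\]

For each $i$ in turn, we reveal $x_iv_1,\ldots,x_iv_\sigma$ one at a time.
For $\GL_N(\bF_q)$, we then reveal $x_i\varphi_1,\ldots,x_i\varphi_\sigma$ as well.
Given the previous steps, the new vector is uniformly distributed on a translate of an orbit under the stabilizer of the earlier $v_l$ and $\varphi_l$.
We claim that this orbit has at least $Q^{N-2\sigma-2}$ elements.

If there is a form, we take a complement $V_1$ of the radical in $\langle v_1,\ldots,v_{l-1}\rangle^\perp$ which is not orthogonal to $v_l$.
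Then $\dim V_1\geq N-2\sigma$, and the stabilizer contains the classical group of $V_1$.
This group is transitive on the non-zero vectors of $V_1$ with given Gram data, and there are at least $Q^{\dim V_1-2}$ of them.
For $\GL_N(\bF_q)$, the claim for $v_l$ is clear.
For $\varphi_l$, we put $Y=\bigcap_{m<l}\Ker\varphi_m$ and take a complement $V_1$ of $Y\cap\langle v_1,\ldots,v_\sigma\rangle$ in $Y$ on which $\varphi_l$ is non-zero.
Then $\dim V_1\geq N-2\sigma$, and the stabilizer contains a copy of $\GL(V_1)$.
This proves the claim.

Hence the conditional probability that a step creates a linear dependence is at most $Q^{k\sigma+2\sigma+2-N}\leq Q^{-3N/4}$.
Such a step multiplies $y^{d_1+d_2}$ by $y$ for $\GL_N(\bF_q)$, and by $y^2$ for the other groups.
In each case, this factor is at most $Q^{N/2+1}$.
There are at most $N$ steps.
Therefore the expectation of $y^{d_1+d_2}$ is at most $(1+Q^{1-N/4})^N\leq2$.
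\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $\chi$ is non-linear and that $\sigma=\supp(g)\geq1$.
By Theorem \ref{thm:add}, there is $\delta=O(N^{-1/6})$ such that
\[
 |\chi(h)|/\chi(1)\leq\chi(1)^{\delta-\supp(h)/N}\qquad\textrm{for all $h\in G$.}
\]
If $\sigma>N/20$, we have $\delta\leq20\delta\sigma/N$, and the claim follows.

Otherwise, we take $k$ and $h$ as in Lemma \ref{lem:prod}.
By Schur's lemma, the expectation of $\chi(h)/\chi(1)$ is $(\chi(g)/\chi(1))^k$.
Lemma \ref{lem:prod} for $y=\chi(1)^{1/N}$ gives
\[
 \Bigl(\frac{|\chi(g)|}{\chi(1)}\Bigr)^k\leq2\chi(1)^{\delta-k\sigma/N}\leq\chi(1)^{\delta+4/N-k\sigma/N},
\]
where we use $\chi(1)\geq Q^{N/4}$ from Proposition \ref{prop:small}.
Since $1/k\leq20\sigma/N$, we obtain the claim by taking $k$-th roots.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $G=\oU_N(\bF_q)$, and let $\chi$ be the isotypic part of the Weil representation for a non-trivial character of the center.
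It is irreducible (\cf \cite[Lemma 4.2]{IT18}).
For a unipotent element $g$ with $M$ Jordan blocks, the character formula in the introduction gives
\[
 \chi(g)=(-1)^N\frac{(-q)^M-1}{q+1}.
\]
Hence $|\chi(g)|/\chi(1)=\chi(1)^{-(1+O(1/N))\supp(g)/N}$ for $1\leq M\leq N-1$.
\end{rem}

\begin{rem}\label{rem:der}
Let $g\in G'$ with $\supp(g)\leq N/2-1$.
Then $g$ is scalar on a plane which is a direct summand of the $g$-module $V$, and which is nondegenerate if there is a form.
The classical group of this plane surjects onto $G/G'$.
Hence all constituents of $\chi|_{G'}$ take the same value at $g$.
Therefore Theorem A holds at $g$ for the irreducible characters of $G'$.
\end{rem}

\section{Product of conjugacy classes}\label{sec:mix}
For $t>0$, let $\zeta(t)$ be the sum of $\rho(1)^{-t}$ over the non-trivial irreducible characters $\rho$ of the quasisimple group $G'$.
For fixed $t$, we have $\zeta(t)\to0$ as $N\to\infty$, uniformly in $q$, by \cite[Theorem 1.2]{LS05}.
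At most $[G:G']$ irreducible characters of $G$ lie over each $\rho$.
Hence we have
\begin{equation}\label{eq:zeta}
 \frac{1}{[G:G']}\sum_{\chi(1)>1}\chi(1)^{-t}\leq\zeta(t).
\end{equation}

\begin{proof}[Proof of Theorem B]
We take $g_i\in\mathcal{C}_i$ and put $r_\chi=\prod_i(\chi(g_i)/\chi(1))$.
In the Frobenius formula for $P$, the linear characters contribute $P_0$.
Hence
\[
 P(h)-P_0(h)=\frac{1}{|G|}\sum_{\chi(1)>1}\chi(1)r_\chi\ol{\chi(h)}.
\]
By Theorem A, we have $|r_\chi|\leq\chi(1)^{-(1-cN^{-1/6})\Sigma/N}$.

Assume that $\Sigma\geq(1+\varepsilon)N$ and that $N$ is large.
By the Cauchy--Schwarz inequality and \eqref{eq:zeta}, we have
\[
 \Bigl(\sum_h|P(h)-P_0(h)|\Bigr)^2\leq\frac{1}{[G:G']}\sum_{\chi(1)>1}\chi(1)^2|r_\chi|^2\leq\zeta(\varepsilon).
\]
If $\Sigma\geq(2+\varepsilon)N$, we similarly have
\[
 |G'|\,|P(h)-P_0(h)|\leq\frac{1}{[G:G']}\sum_{\chi(1)>1}\chi(1)^2|r_\chi|\leq\zeta(\varepsilon/2).
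\]
These give the first and the third claims.

Assume that $\Sigma\leq(1-\varepsilon)N$.
Intersecting the largest eigenspaces of the $x_i$, we see that $P$ is supported on the elements $h$ with $M(h)\geq\varepsilon N$.
By \eqref{eq:cent}, such an element has a centralizer of order at least $q^{\varepsilon^2N^2/2-O(N)}$.
The group $G$ has $q^{O(N)}$ conjugacy classes (\cf \cite{FG12}), and $[G:G']\leq q+1$.
Hence the $P_0$-measure of these elements tends to $0$, which gives the second claim.
\end{proof}

\begin{rem}
The second claim of Theorem B shows that, for none of the four families of groups, the factor $1-cN^{-1/6}$ in Theorem A can be replaced by a constant larger than $1$.
Indeed, the proof of the first claim would then give equidistribution below the threshold.
\end{rem}

\begin{rem}
Fix integers $m_1,\ldots,m_k$, and assume $M(g_i)=N/m_i+o(N)$.
This holds for elements of order $m_i$ with evenly distributed eigenvalues.
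Then Theorem A gives $|\chi(g_i)|\leq\chi(1)^{1/m_i+o(1)}$, which is the analogue of the bound in \cite{FL95}.
The third claim of Theorem B applies exactly when $\sum_i(1-1/m_i)>2$, that is, in the whole hyperbolic range.
If moreover $g_1\cdots g_k\in G'$, the equation $x_1\cdots x_k=1$ has $(1+o(1))|\mathcal{C}_1|\cdots|\mathcal{C}_k|/|G'|$ solutions with $x_i\in\mathcal{C}_i$, uniformly in $q$.
\end{rem}

\end{document}
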